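\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{Dimensions and metric geometry of golden mean Siegel boundaries in the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the boundary of the golden mean Siegel disc of a strongly dissipative complex H\'enon map. We find the distance between any two points of this curve, up to a logarithmic factor, in terms of the Siegel disc of the quadratic polynomial and the modulus of the Jacobian. It follows that the Hausdorff, box and packing dimensions of the curve and the $L^q$-spectrum of its invariant measure do not depend on the Jacobian, and that no subarc is rectifiable. We also obtain the exact H\"older exponent of the conjugacy between any two such curves.
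\end{abstract}

\section{Introduction}

The geometry of Siegel discs of quadratic polynomials has been studied since the 1980s. Work of Douady, Ghys, Herman and \'Swi\k{a}tek, see \cite{Do}, showed that for rotation numbers of bounded type the boundary is a quasicircle through the critical point. In 1998 McMullen \cite{Mc} proved that for quadratic irrationals the boundary is asymptotically self-similar about this point, and in 2002 Graczyk and Jones \cite{GJ} proved that each of its subarcs has Hausdorff dimension greater than $1$. For the golden mean, Burbanks, Osbaldestin and Stirnemann \cite{BOS} showed with computer assistance that the dimension is less than $1.08523$.

Much less is known in two complex variables. Gaidashev, Radu and Yampolsky \cite{GRY} used the renormalisation theory of \cite{GY} to show that the golden mean Siegel disc of a H\'enon map with small Jacobian is bounded by a Jordan curve. Yampolsky and Yang \cite{YY} proved that this curve is not $C^1$. Yang then showed that the curves are not rigid, in that Jacobians of different modulus limit the H\"older exponent of the conjugacy between them \cite{Y1}, and that they need not be quasicircles \cite{Y2}. These results leave open the dimension of the curves, and even their rectifiability. They also give no positive regularity for the conjugacy.

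Similar questions arose earlier for period doubling Cantor sets of real H\'enon maps, whose non-rigidity was discovered by de Carvalho, Lyubich and Martens \cite{CLM}. They asked how regular the conjugacy is when the Jacobians agree and, following Avila, whether the Hausdorff dimension depends only on the Jacobian. In that setting Lyubich and Martens \cite{LM} showed that the loss of rigidity is confined to a set of measure zero, so that the dimension of the invariant measure is universal.

Here we solve the dimension problem for Siegel boundaries and determine the H\"older exponent of the conjugacy. Both results come from one formula for the metric on the curve. Our approach rests on a comparison of scales. For two points at distance $\delta$, the renormalisation of depth about $\log\log(1/\delta)$ is one-dimensional up to an error much smaller than $\delta$, while reaching this depth distorts distances by only a power of $\log(1/\delta)$.

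Let $\theta=(\sqrt5-1)/2$, let $\T=\mathbb{R}/\mathbb{Z}$, and write $\|t\|$ for the distance from $t$ to $0$ in $\T$. For $b\in\C$ with $|b|<1$ let
\[
H_b(x,y)=(x^2+c_b-by,\ x),
\]
where $c_b$ is chosen so that $H_b$ has a fixed point with eigenvalues $e^{2\pi i\theta}$ and $be^{-2\pi i\theta}$. The Jacobian of $H_b$ is $b$. The Siegel disc is the maximal invariant holomorphic disc through the fixed point on which $H_b$ is conjugate to a rotation. We write $P(x)=x^2+c_0$.

\begin{defn}[Siegel boundary]
By \cite{GRY} there is $b_0>0$ such that for $0<|b|<b_0$ the boundary $\cC_b\subset\C^2$ of the Siegel disc is the image of an embedding $g_b:\T\to\C^2$ with
\[
H_b(g_b(t))=g_b(t+\theta).
\]
We let $\cC_0\subset\C$ be the boundary of the Siegel disc of $P$, parametrised by $z:\T\to\cC_0$ with $P(z(t))=z(t+\theta)$ and $z(0)=0$. The \emph{invariant measure} $\mu_b$ on $\cC_b$ is the image of Lebesgue measure on $\T$.
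\end{defn}

The origin of the parametrisation $g_b$ is fixed by renormalisation, in Theorem \ref{ren}, so that $g_b(0)$ plays the role of the critical point. The \emph{conjugacy} $h_{b,b'}:\cC_b\to\cC_{b'}$ matches points with the same parameter.

\begin{defn}
For a compactly supported probability measure $\mu$ and $q\in\mathbb{R}$ let
\[
M_q(\mu,r)=\int\mu(B(p,r))^{q-1}\,d\mu(p),
\]
where balls are closed. The \emph{upper} and \emph{lower $L^q$-spectra} of $\mu$ are the upper and lower limits of $\log M_q(\mu,r)/(-\log r)$ as $r\to0$.
\end{defn}

For the various dimensions of sets see \cite{Fa}. The metric formula needs more notation and appears as Theorem \ref{main}. Its chief consequences are as follows.

\begin{thm}\label{summary}
Let $|b|,|b'|<b_0$.

(1) The Hausdorff, packing, lower box and upper box dimensions of $\cC_b$ equal the corresponding dimensions of $\cC_0$. Every subarc of $\cC_b$ has Hausdorff dimension greater than $1$.

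(2) For all real $q$ the upper and lower $L^q$-spectra of $\mu_b$ equal those of $\mu_0$.

(3) The supremum of the exponents in $(0,1]$ for which $h_{b,b'}$ is H\"older is
\[
\omega(b,b')=\begin{cases}1&\text{if }|b'|\le|b|,\\[1mm]
\dfrac12\Big(1+\dfrac{\log|b'|}{\log|b|}\Big)&\text{if }|b'|>|b|,\end{cases}
\]
where the second expression is read as $1/2$ when $b=0$.
\end{thm}

The restriction to the golden mean and to small $b$ comes from the renormalisation theorem that we quote, whose proof is computer-assisted. We do not decide whether the conjugacy is smooth when $|b|=|b'|$.

In Section 3 we set up the renormalisation, state the metric formula and deduce Theorem \ref{summary} from it. The formula is proved in Section 4.

\section{An Example}

Fix $0<|b|<b_0$ and consider the four curves $\cC_b$, $\cC_{ib}$, $\cC_{b^2}$ and $\cC_0$. By Theorem \ref{summary} and \cite{BOS} they share one Hausdorff dimension, which lies between $1$ and $1.08523$. They are nevertheless metrically different, since
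\[
\omega(b,ib)=\omega(ib,b)=\omega(b,b^2)=\omega(b,0)=1,\qquad \omega(b^2,b)=\tfrac34,\qquad \omega(0,b)=\tfrac12 .
\]

To see where these numbers come from, take two points of $\cC_0$ at distance $r$, one of them the critical point. After $j$ iterations they are roughly $r^2$ apart. A H\'enon map is invertible, and the corresponding points of $\cC_b$ retain a further separation of roughly $|b|^jr$ in the contracting direction. With $r=|b|^{2j}$ their distance is thus about $|b|^{4j}$ in $\cC_{b^2}$ but about $|b|^{3j}$ in $\cC_b$, which accounts for the exponent $3/4$. The extra term matters only for points extremely close to the forward orbit of $g_b(0)$, and there are too few of these to alter the dimension.

\section{Renormalisation and a model metric}

We write $x\lesssim y$ if $x\le Cy$ for a constant $C$, and $x\asymp y$ if also $y\lesssim x$. Constants may depend on $b$ and may change from line to line. We often abbreviate $H_b$ and $g_b$ to $H$ and $g$. We use two standard properties of the golden mean:
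\begin{equation}\label{golden}
\|l\theta\|\ge\frac1{3l}\qquad(l\ge1),
\end{equation}
and every arc of $\T$ of length $r$ is met by any $C/r$ consecutive points of an orbit of $t\mapsto t+\theta$.

Let $\sigma=\theta^4$, $I=[-\theta,1]$ and $I'=\theta+\sigma I\subset(0,1)$. Define
\[
T(t)=t-\theta\quad(0\le t\le1),\qquad T(t)=t+1\quad(-\theta\le t<0).
\]
On $[-\theta,1)$ this is an irrational rotation. The first return map to $\theta+\sigma[-\theta,1)$ has return times $8$ and $5$, and $t\mapsto\theta+\sigma t$ conjugates $T$ to it. When following orbits we use these half-open intervals.

The next theorem collects the results of \cite{GY,GRY} in the form given in \cite[Sections 2.2 and 3.1]{YY}. Our normalisation of $H_b$ differs from the one there by a scaling of the second coordinate. The case $b=0$, with $g_0(t)=(z(t),z(t-\theta))$, is the one-dimensional theory, see also \cite{Mc}.

\begin{thm}\label{ren}
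There are $b_0>0$, a number $\lambda$ with $0<|\lambda|<1$, topological discs $Z_1,Z_2\subset\C$ containing $0$, holomorphic maps $\eta:Z_1\to\C$ and $\xi:Z_2\to\C$ whose only critical point is $0$, and a quasisymmetric embedding $x_*:I\to\C$ with
\[
x_*(0)=0,\qquad x_*([0,1])\subset Z_1,\qquad x_*([-\theta,0])\subset Z_2,
\]
for which the following holds. For each $|b|<b_0$ and $n\ge0$ there are an arc $\gamma_n=(x_n,y_n):I\to\C^2$, holomorphic maps $A_n:Z_1^2\to\C^2$ and $B_n:Z_2^2\to\C^2$, and an injective holomorphic map $\phi_n$ on $Z_1^2\cup Z_2^2$ such that:

(R1) $A_n\gamma_n(t)=\gamma_n(t-\theta)$ on $[0,1]$ and $B_n\gamma_n(t)=\gamma_n(t+1)$ on $[-\theta,0]$. A diagonal linear map $\Psi_0$ conjugates $(A_0,B_0)$ to $(H_b^2,H_b)$, and $\Psi_0\gamma_0(t)=g_b(-\theta^2t)$.

(R2) $\phi_n\gamma_{n+1}(t)=\gamma_n(\theta+\sigma t)$, and $\phi_n$ conjugates $(A_{n+1},B_{n+1})$ to the compositions of $A_n$ and $B_n$ that give the first return to $\gamma_n(I')$. The first coordinate of $A_n\phi_n(x,y)$ has the form $\lambda_nx+e_n$.

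(R3) There are $\eps,\rho\in(0,1)$ and holomorphic functions $\eta_n,\xi_n$ with
\[
|A_n(x,y)-(\eta_n(x),\eta_n(x))|\lesssim\eps^{2^n},\qquad |B_n(x,y)-(\xi_n(x),\xi_n(x))|\lesssim\eps^{2^n}.
\]
Moreover, uniformly and with error $O(\rho^n)$,
\[
(\eta_n,\xi_n,\lambda_n,e_n)\to(\eta,\xi,\lambda,0),\quad \gamma_n\to(x_*,x_*),\quad \phi_n(x,y)\to(\eta^{-1}(\lambda x),\eta^{-1}(\lambda y)),
\]
where $\eta^{-1}$ is a univalent branch.
\end{thm}

Let $\Sigma_n$ be the map given by $A_n$ on $\gamma_n([0,1])$ and by $B_n$ on the rest of $\gamma_n(I)$. By (R3) and Cauchy's estimates there is $K\ge2$ which, for all $n$, bounds the derivatives of $\Sigma_n$, $\phi_n$ and $\phi_n^{-1}$ on the arcs where they act, as well as the Lipschitz constant of $A_n\phi_n$ on $\gamma_{n+1}(I)$.

Put $\kappa_n=-\theta^2\sigma^n$ and let $X$ be the first coordinate of $g$. Since $A_n\phi_n\gamma_{n+1}(t)=\gamma_n(\sigma t)$, we have for $s,t\in I$
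\begin{align}
|g(\kappa_ns)-g(\kappa_nt)|&\lesssim K^n|\gamma_n(s)-\gamma_n(t)|,\label{lip}\\
|X(\kappa_ns)-X(\kappa_nt)|&\asymp|\lambda|^n|x_n(s)-x_n(t)|.\label{affine}
\end{align}
For \eqref{affine} we used the last sentence of (R2) and $|\lambda_0\cdots\lambda_{n-1}|\asymp|\lambda|^n$. The map $\Psi_n=\Psi_0\phi_0\cdots\phi_{n-1}$ conjugates $A_n$ and $B_n$ to iterates of $H$ of order comparable to $\sigma^{-n}$. By induction,
\begin{equation}\label{chart}
\Psi_n\gamma_n(t)=g(\kappa_nt-r_n\theta),
\end{equation}
where $r_n\lesssim\sigma^{-n}$ is the sum of the orders of $A_0,\dots,A_{n-1}$.

Our first lemma shows that derivatives grow slowly along the curve.

\begin{lem}\label{growth}
There is $C$ such that $\|DH^m(g(t))\|\lesssim m^C$ for all $t\in\T$ and $m\ge1$.
\end{lem}

\begin{proof}
Let $G_n(m)$ be the supremum of $\|D\Sigma_n^i\|$ over $\gamma_n([-\theta,1))$ and $0\le i\le m$, so that $G_n(m)=1$ for $m<1$. An orbit segment of $\Sigma_n$ of length at most $m$ consists of at most $8$ steps, then at most $m/5$ complete returns to $\gamma_n(I')$, then at most $8$ further steps. By (R2),
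\[
G_n(m)\le K^{18}G_{n+1}(m/5),
\]
so $G_0(m)\le K^{18(1+\log_5m)}$. Finally $\Psi_0$ conjugates $\Sigma_0$ to the first return map of $H$ to the arc $g(-\theta^2I)$, whose return times are $1$ and $2$.
\end{proof}

We now pass from derivatives to pairs of points. For distinct $s,t\in\T$ and $j\in\mathbb{Z}$ write
\begin{gather*}
\delta=\|s-t\|,\qquad L=2+\log(1/\delta),\\
u_j=|z(s+j\theta)-z(t+j\theta)|,\qquad v_j=g(s+j\theta)-g(t+j\theta).
\end{gather*}
We write $x\lessapprox y$ if $x\le L^Cy$ for a constant $C$. The form of $H$ gives the exact relation
\begin{equation}\label{secant}
v_{j+1}=S_jv_j,\qquad S_j=\begin{pmatrix}X(s+j\theta)+X(t+j\theta)&-b\\1&0\end{pmatrix}.
\end{equation}
Here $\det S_j=b$ and $\|S_j-DH(g(t+j\theta))\|\le|v_j|$. Any statement about $(s,t)$ may of course be applied to $(s+j\theta,t+j\theta)$, which has the same $\delta$.

\begin{lem}\label{products}
(a) Let $D_1,\dots,D_N$ be matrices such that all products of consecutive terms have norm at most $M\ge1$, and let $\|D_l'-D_l\|\le\zeta\le1/(2NM)$ for all $l$. Then each product of consecutive $D_l'$ has norm at most $2M$ and differs from the corresponding product of the $D_l$ by at most $2NM^2\zeta$.

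(b) There is $C$ such that if $N\ge2$ and $|v_0|\le N^{-C}$ then $\|S_{m-1}\cdots S_0\|\le N^C$ for $0\le m\le N$.
\end{lem}

\begin{proof}
Part (a) follows by induction on the length of the product from
\[
D_m'\cdots D_i'-D_m\cdots D_i=\sum_{l=i}^m D_m\cdots D_{l+1}(D_l'-D_l)D_{l-1}'\cdots D_i'.
\]
For (b), Lemma \ref{growth} lets us take $D_l=DH(g(t+l\theta))$ with $M$ a fixed power of $N$. Suppose $|v_0|\le1/(4NM^2)$ and that $\|S_{l-1}\cdots S_0\|\le2M$ for all $l<m$. Then $|v_l|\le1/(2NM)$ for $l<m$, so (a) gives $\|S_{m-1}\cdots S_0\|\le2M$.
\end{proof}

The parametrisation $z$ is quasisymmetric \cite{Do}. That is, there is a homeomorphism $\psi$ of $[0,\infty)$ with
\[
|z(s)-z(t)|\le\psi\big(\|s-t\|/\|s'-t\|\big)\,|z(s')-z(t)|
\]
whenever $s'\ne t$. Quasisymmetric embeddings of arcs and circles are bi-H\"older, so there are $0<\alpha\le\beta$ with
\begin{equation}\label{holder}
\delta^\beta\lesssim u_j\lesssim\delta^\alpha,\qquad |x_*(s')-x_*(t')|\gtrsim|s'-t'|^\beta\quad(s',t'\in I).
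\end{equation}
The next lemma contains everything else that we need about the polynomial.

\begin{lem}\label{poly}
There is $C$ such that if $N\ge2$, $\delta\le N^{-C}$ and $0\le m\le N$, then

(a) $u_m\le N^Cu_0$;

(b) $u_0\le N^Cu_m$, provided that $\|t+l\theta\|\ge1/N$ for $0\le l<m$;

(c) $u_0^2\le N^Cu_m$.
\end{lem}

\begin{proof}
(a) Apply Lemma \ref{products}(b) with $b=0$, using \eqref{holder}. The top left entry of $S_{m-1}\cdots S_0$ then has modulus $u_m/u_0$.

(b) The critical values of $P^m$ are $z(l\theta)$ for $1\le l\le m$. By hypothesis and \eqref{holder} they avoid a disc of radius $R\asymp N^{-\beta}$ about $z(t+m\theta)$. On this disc $P^m$ has an inverse branch $f$ taking the centre to $z(t)$. Preimages of a bounded set under iterates of $P$ are uniformly bounded, so $|f'|\lesssim1/R$ on the concentric disc of half the radius. If $C$ is large, this smaller disc contains the short arc of $\cC_0$ from $z(t+m\theta)$ to $z(s+m\theta)$. By uniqueness of lifts $f(z(s+m\theta))=z(s)$, and so $u_0\lesssim u_m/R$.

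(c) We first show that $u_1\gtrsim u_0^2$ for every pair. We may assume $\|s\|\le\|t\|$. Choose $c>0$ with $\psi(c)\le1$. If $\delta\le c\|t\|$ then $u_0\le|z(t)|$, so
\[
u_1=u_0|z(s)+z(t)|\ge u_0(2|z(t)|-u_0)\ge u_0^2 .
\]
If $\delta>c\|t\|$ then quasisymmetry gives $|z(t)|^2=|z(t+\theta)-z(\theta)|\lesssim u_1$, and likewise $|z(s)|^2\lesssim u_1$. Again $u_0^2\lesssim u_1$.

By \eqref{golden} at most one of the points $t+l\theta$ with $0\le l<m$ is closer than $1/(6N)$ to $0$. Use the inequality just proved at this step, and use (b), with $6N$ in place of $N$, before and after it. If there is no such step, (b) suffices because $u_0$ is bounded.
\end{proof}

\begin{defn}[Model metric]
For $|b|<1$ and $s,t\in\T$ let
\[
d_b(s,t)=\sup_{j\ge0}|b|^j\,|z(s-j\theta)-z(t-j\theta)|=\sup_{j\ge0}|b|^ju_{-j},
\]
so that $d_0(s,t)=|z(s)-z(t)|$.
\end{defn}

This is a weighted metric on backward orbits of $P$ in $\cC_0$. For $|b|<1$ and small $\delta$ only boundedly many powers of $L$ terms matter, because by \eqref{holder}
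\begin{equation}\label{tail}
|b|^ju_{-j}\lesssim|b|^{L^2}\lesssim u_0\qquad(j>L^2).
\end{equation}
Our main result is that $d_b$ describes the Euclidean metric on $\cC_b$.

\begin{thm}\label{main}
Let $0<|b|<b_0$. There is $C$ such that for all distinct $s,t\in\T$, with $L=2+\log(1/\|s-t\|)$,
\[
L^{-C}d_b(s,t)\le|g_b(s)-g_b(t)|\le L^Cd_b(s,t).
\]
\end{thm}

The proof is given in Section 4. The factor $L^C$ cannot always be replaced by a constant. Indeed $d_b$ inherits quasisymmetry from $z$, so $\cC_b$ would then be a quasicircle, and this fails for some $b$ by \cite{Y2}.

By Theorem \ref{main} and \eqref{holder}, $g_b$ is bi-H\"older, and $h_{b,0}$ is Lipschitz up to a logarithmic factor. The three corollaries below together give Theorem \ref{summary}. In the first we give the empty set dimension $0$.

\begin{cor}\label{haus}
Let $0<|b|<b_0$. Then $\dim_H g_b(Y)=\dim_H z(Y)$ for every $Y\subseteq\T$. In particular every subarc of $\cC_b$ has Hausdorff dimension greater than $1$ and is not rectifiable. Moreover, each level set of the upper or lower local dimension of $\mu_b$ has the same Hausdorff dimension as the corresponding set for $\mu_0$.
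\end{cor}

\begin{proof}
For $m\ge1$ let
\[
\T_m=\{t\in\T:\|t-j\theta\|\ge(j+1)^{-m}\text{ for all }j\ge1\}.
\]
The set $Y_0=\T\setminus\bigcup_m\T_m$ is covered, for each $m$, by arcs of lengths $2(j+1)^{-m}$, $j\geq 1$. Hence it has Hausdorff dimension $0$, as do its H\"older images $g(Y_0)$ and $z(Y_0)$.

Let $t\in\T_m$ and let $s$ be any point near $t$. Lemma \ref{poly}(b), with $N$ about $(L^2+1)^m$, gives $u_{-j}\lessapprox u_0$ for $j\le L^2$. By \eqref{tail} and Theorem \ref{main},
\begin{equation}\label{pointwise}
u_0\lessapprox|v_0|\lessapprox u_0,
\end{equation}
with constants depending on $m$. So $g\circ z^{-1}$ is bi-H\"older on $z(\T_m)$ with every exponent less than $1$, and the first claim follows by countable stability. The claim about subarcs then follows from \cite{GJ}. Since $s$ is unrestricted in \eqref{pointwise}, the upper and lower local dimensions of $\mu_b$ at $g(t)$ equal those of $\mu_0$ at $z(t)$ for all $t\notin Y_0$. This gives the last claim.
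\end{proof}

\begin{cor}\label{lq}
Let $0<|b|<b_0$. The upper and lower $L^q$-spectra of $\mu_b$ equal those of $\mu_0$ for all $q\in\mathbb{R}$. The lower box, upper box and packing dimensions of $\cC_b$ equal those of $\cC_0$.
\end{cor}

\begin{proof}
For small $r$ put $\ell=\log(1/r)$ and $N=\lceil\ell^2\rceil$. We claim that there is $C$ such that, with $r'=\ell^Cr$, for all pairs $s,t$
\begin{equation}\label{sandwich}
|v_0|\le r\ \Rightarrow\ u_0\le r',\qquad\qquad u_{-N}\le r\ \Rightarrow\ |v_0|\le r'.
\end{equation}
Both $u_0$ and $|v_0|$ are $O(\delta^{\alpha/2})$, so both conclusions hold if $\delta\le r^{2/\alpha}$. Otherwise $L\lesssim\ell$, and the first implication is immediate from Theorem \ref{main}. For the second, $u_{-N}\le r$ forces $\delta\lesssim r^{1/\beta}$, so Lemma \ref{poly}(a) gives $u_{-j}\le N^Cr$ for $0\le j\le N$. For $j>N$ we have $|b|^ju_{-j}\lesssim|b|^N\le r$. Now apply Theorem \ref{main} again.

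By \eqref{sandwich},
\[
\mu_b(B(g(t),r))\le\mu_0(B(z(t),r')),\qquad \mu_0(B(z(t-N\theta),r))\le\mu_b(B(g(t),r')).
\]
Raise these to the power $q-1$ and integrate over $t$. As Lebesgue measure is invariant under rotation, for $q\ge1$ we get
\[
M_q(\mu_b,r)\le M_q(\mu_0,r'),\qquad M_q(\mu_0,r)\le M_q(\mu_b,r'),
\]
with both inequalities reversed for $q\le1$. The map $r\mapsto r'$ is a homeomorphism near $0$ and $\log r'/\log r\to1$, so the spectra agree.

Similarly, \eqref{sandwich} turns a cover of either curve by sets of diameter at most $r$ into a cover of the other by the same number of sets of diameter at most $r'$. So the box dimensions agree. Finally, each curve is covered by finitely many forward images of any of its subarcs, under maps that are Lipschitz on the curve. Thus every subarc has full upper box dimension, and the packing dimension equals the upper box dimension, see \cite{Fa}.
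\end{proof}

In the last corollary the upper bound on the exponent is the non-rigidity phenomenon of \cite{CLM,Y1}, and we test on pairs of the kind used there. The new statement is that this bound is the true exponent.

\begin{cor}\label{rigid}
Let $|b|,|b'|<b_0$. Then $h_{b,b'}$ is H\"older with every exponent less than $\omega=\omega(b,b')$, and with no exponent in $(\omega,1]$.
\end{cor}

\begin{proof}
By Theorem \ref{main} it is enough to compare $d_{b'}$ with $d_b$ for small $\delta$. If $|b'|\le|b|$ then $d_{b'}\le d_b$. Suppose $|b'|>|b|$ and put $a=\log|b'|/\log|b|\in[0,1)$, so that $\omega=(1+a)/2$. For $j\le L^2$, Lemma \ref{poly}(c) gives $u_{-j}\lessapprox u_0^{1/2}\le d_b^{1/2}$. Hence
\[
|b'|^ju_{-j}\le(|b|^ju_{-j})^a\,u_{-j}^{1-a}\lessapprox d_b^{\,a+(1-a)/2}=d_b^{\,\omega},
\]
where the factor with exponent $a$ is omitted if $b=0$. Together with \eqref{tail} this gives $d_{b'}\lessapprox d_b^{\,\omega}$.

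For sharpness suppose first that $b\ne0$. For large $j$ choose a small $\delta>0$ with $|z(\delta)|=|b|^j$, and take $t=j\theta$ and $s=t+\delta$. Then $L\asymp j$, $u_{-j}=|b|^j$ and $u_{1-j}=|b|^{2j}$. Lemma \ref{poly}(a) gives $u_{-i}\lessapprox|b|^{2j}$ for $0\le i<j$. Lemma \ref{poly}(b) and \eqref{golden} give $u_{-i}\lessapprox|b|^j$ for $j\le i\le L^2$. With \eqref{tail} we obtain
\[
d_b(s,t)\lessapprox|b|^{2j},\qquad d_{b'}(s,t)\ge|b'|^j|b|^j=(|b|^{2j})^\omega .
\]
If $b=0$, take $t=\theta$ and $s=\theta+\delta$. Then $d_0(s,t)=|z(\delta)|^2$ and $d_{b'}(s,t)\ge|b'||z(\delta)|$.
\end{proof}

\section{Calculating distances on the boundary}

We need two more facts about renormalisation. The first complements Lemma \ref{growth} with a lower bound along the orbit of $g(\theta)$, the analogue of the critical value.

\begin{lem}\label{lower}
Let $b\ne0$. There is $C$ such that $\|DH^m(g(\theta))\|\gtrsim m^{-C}$ for all $m\ge1$.
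\end{lem}

\begin{proof}
Write $p_l=g(l\theta)$. Fix $n_0$, to be chosen below, and let $l_{n_0}$ be the first positive $l$ with $p_l\in\Psi_{n_0}\gamma_{n_0}([-\theta,1))$. By \eqref{chart}, $l_{n_0}\lesssim\sigma^{-n_0}$. Given $l_n$, apply $\Sigma_n$ to $\Psi_n^{-1}(p_{l_n})$ at least once, and stop on reaching $\gamma_n(I')$. This takes at most $8$ steps and defines a time $l_{n+1}$ with $p_{l_{n+1}}\in\Psi_{n+1}\gamma_{n+1}(I)$. We have $l_{n+1}\asymp\sigma^{-n}$, with constants independent of $n_0$.

Suppose that $\Sigma_n$ is applied at $\gamma_n(t)=\Psi_n^{-1}(p_l)$ during this process. By \eqref{chart}, $\kappa_nt=(l+r_n)\theta$ in $\T$, where $1\le l+r_n\lesssim\sigma^{-n}$. So \eqref{golden} gives $|t|\ge c$ for some $c>0$ independent of $n$ and $n_0$.

By (R3), as $n\to\infty$ the derivative of $\Sigma_n$ at such a point is uniformly close to a map $(u,v)\mapsto(\zeta u,\zeta u)$. Here $\zeta$ is $\eta'(x_*(t))$ or $\xi'(x_*(t))$, and is bounded away from $0$. Likewise the derivative of $\phi_n^{-1}$ at $\gamma_n(t)$, for $t\in I'$, is uniformly close to the scalar matrix $\lambda^{-1}\eta'(x_*(t))$, which is also bounded away from $0$. Hence, if $n_0$ is large, each application of $\Sigma_n$ maps the cone $\{|v|\le3|u|\}$ into $\{|v|\le2|u|\}$, and each $\phi_n^{-1}$ maps the second cone into the first. In both cases $|u|$ is multiplied by at least a fixed positive constant.

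Follow the vector $(1,0)$ through the process, in which $\Sigma_n$ is always applied between two changes of level. We find that the derivative of $\Psi_n^{-1}H^{l_n-l_{n_0}}\Psi_{n_0}$ at the starting point has norm at least $K^{-Cn}$. Since $\|D\Psi_n^{-1}\|\lesssim K^n$ and $H$ is invertible,
\[
\|DH^{l_n-1}(p_1)\|\gtrsim K^{-Cn}\gtrsim l_n^{-C'} .
\]
Given $m$, take the least $n>n_0$ with $l_n-1\ge m$, so that $l_n\lesssim m$. Then
\[
\|DH^{l_n-1}(p_1)\|\le\|DH^{l_n-1-m}(p_{m+1})\|\,\|DH^m(p_1)\|,
\]
and Lemma \ref{growth} completes the proof.
\end{proof}

The second fact upgrades the uniform convergence of $x_k$ to convergence of increments, down to a scale that is doubly exponentially small in $k$. Let
\[
J=[-\theta+\sigma/2,\ 1-\sigma/2],
\]
which contains $[-1/2,1/2]$.

\begin{lem}\label{increments}
Let $|b|<b_0$. For all large $k$, all $t\in J$ and all $s\in I\setminus\{t\}$,
\[
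\left|\frac{x_k(s)-x_k(t)}{x_*(s)-x_*(t)}-1\right|\lesssim\rho^k+\eps^{2^k}|s-t|^{-\beta}.
\]
\end{lem}

\begin{proof}
Fix a small constant $\delta_0\le\sigma^2/4$. Starting from $(k,s,t)$, we change a triple $(n,s',t')$ by the following two moves, stopping as soon as $|s'-t'|\ge\delta_0$:
\[
(n,s',t')\mapsto\begin{cases}(n+1,\ s'/\sigma,\ t'/\sigma)&\text{if }t'\in\sigma J,\\ (n,\ Ts',\ Tt')&\text{if }t'\notin\sigma J.\end{cases}
\]
Points of $J\setminus\sigma J$ have modulus greater than $\sigma/2$, and so $T(J\setminus\sigma J)\subset J$. Thus $t'$ stays in $J$ and $s'$ stays in $I$, and in the second move both lie on the same side of $0$. As $T$ is a minimal rotation, the second move is made a bounded number of times for each $n$. It preserves $|s'-t'|$, while the first move multiplies this by $1/\sigma$. So the process stops, and $|s'-t'|\ge|s-t|$ throughout.

We follow the ratio
\[
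R=\frac{x_n(s')-x_n(t')}{x_*(s')-x_*(t')}.
\]
By (R2) we have $x_n(\sigma t')=\lambda_nx_{n+1}(t')+e_n$, and in the limit $x_*(\sigma t')=\lambda x_*(t')$. So the first move multiplies $R$ by $\lambda/\lambda_n=1+O(\rho^n)$.

For the second move suppose $t'>0$; the other case is the same with $\xi$ in place of $\eta$. Write $f[x,x']=(f(x)-f(x'))/(x-x')$, with $f[x,x]=f'(x)$. By (R1) and (R3),
\begin{align*}
x_n(Ts')-x_n(Tt')&=\eta_n[x_n(s'),x_n(t')]\,(x_n(s')-x_n(t'))+O(\eps^{2^n}),\\
x_*(Ts')-x_*(Tt')&=\eta[x_*(s'),x_*(t')]\,(x_*(s')-x_*(t')).
\end{align*}
Since $t'>\sigma/2$, the second divided difference is bounded away from $0$ when $\delta_0$ is small, and the first differs from it by $O(\rho^n)$. By \eqref{holder} the new ratio is therefore
\[
(1+O(\rho^n))R+O(\eps^{2^n}|s-t|^{-\beta}).
\]
For $k$ large we can solve for the old ratio in terms of the new one, obtaining an expression of the same form.

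When the process stops, $|s'-t'|\ge\delta_0$, so $R=1+O(\rho^k)$ by (R3). We now work back to the initial triple. The multiplicative errors combine to $1+O(\rho^k)$, and the additive errors sum to $O(\eps^{2^k}|s-t|^{-\beta})$.
\end{proof}

We can now compare the two curves on a logarithmically small arc about $0$. From here on $0<|b|<b_0$, and we return to the notation $\delta$, $L$, $u_j$ and $v_j$ for a pair $s,t\in\T$.

\begin{lem}\label{local}
For all small $\delta$ there is $r=r(\delta)$ with $1/r\lessapprox1$ such that, for every pair at distance $\delta$ with $\|t\|\le r$,
\[
u_0\lesssim|v_0|\lessapprox u_0 .
\]
\end{lem}

\begin{proof}
Let $k=\lceil\log_2L\rceil+k_1$, where the constant $k_1$ is so large that $\eps^{2^k}\le\delta^{\beta+1}$ for the values of $\eps$ belonging to both $b$ and $0$. Put $r=|\kappa_k|/2$. Then $1/r$, $K^k$ and $|\lambda|^{-k}$ are all bounded by powers of $L$.

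If $\|t\|\le r$ and $\delta$ is small, we may write $t=\kappa_k\hat t$ and $s=\kappa_k\hat s$ with $\hat t\in J$, $\hat s\in I$ and $|\hat s-\hat t|\ge\delta$. Let $w=|x_*(\hat s)-x_*(\hat t)|$. By Lemma \ref{increments} and \eqref{affine}, applied to both $b$ and $0$,
\[
|X(s)-X(t)|\asymp|\lambda|^kw\asymp u_0 .
\]
In particular $u_0\lesssim|v_0|$. Every point of $\gamma_k(I)$ is an image under $A_k$ or $B_k$, so (R3) gives $|x_k-y_k|\lesssim\eps^{2^k}\lesssim w$ on $I$. Hence by \eqref{lip} and Lemma \ref{increments},
\[
|v_0|\lesssim K^k|\gamma_k(\hat s)-\gamma_k(\hat t)|\lesssim K^kw\lessapprox u_0 .\qedhere
\]
\end{proof}

It remains to carry this estimate around the curve using the dynamics.

\begin{proof}[Proof of Theorem \ref{main}]
When $\delta$ is bounded below, both quantities in the theorem are comparable to $1$. So we assume throughout that $\delta$ is small. Let $U=\{t\in\T:\|t\|\le r\}$, with $r$ as in Lemma \ref{local}. Choose an integer $N\ge1/r$ with $N\lessapprox1$ such that any $N$ consecutive points of an orbit of the rotation include a point of $U$.

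\emph{Part (1): a first upper bound.} Choose $0\le i<N$ with $t-i\theta\in U$. By Lemma \ref{local} and \eqref{holder}, $|v_{-i}|\lessapprox u_{-i}\lesssim\delta^\alpha$. This is smaller than any fixed power of $1/N$, so Lemma \ref{products}(b) applies and gives
\begin{equation}\label{crude}
|v_0|\lessapprox u_{-i}.
\end{equation}
In particular $g$ is H\"older with exponent $\alpha/2$. Consequently Lemma \ref{products}(b) applies at every point of the orbit of the pair: any product of consecutive matrices $S_l$, whose length is at most a fixed power of $L$, has norm $\lessapprox1$.

\emph{Part (2): the lower bound.} Let $m\ge0$ be least such that $t+m\theta\in U$, so $m<N$. By Lemma \ref{poly}(b), Lemma \ref{local} and Part (1), in that order,
\[
u_0\lessapprox u_m\lesssim|v_m|\lessapprox|v_0| .
\]
The same argument gives $u_{-j}\lessapprox|v_{-j}|$ for all $j$, with the same constant.

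Let $0\le j\le L^2$. The $2\times2$ matrix $S=S_{-1}\cdots S_{-j}$ has determinant $b^j$, so $\|S^{-1}\|=\|S\|/|b|^j\lessapprox|b|^{-j}$. Therefore
\[
|b|^ju_{-j}\lessapprox|b|^j|v_{-j}|=|b|^j|S^{-1}v_0|\lessapprox|v_0| .
\]
With \eqref{tail} this proves $d_b(s,t)\lessapprox|v_0|$.

\emph{Part (3): the upper bound.} Let $a$ be a large constant, with $L^{-a}\le r$. Suppose first that $\|t-j\theta\|\ge L^{-a}$ for all $1\le j<N$. Then Lemma \ref{poly}(b) gives $u_{-i}\lessapprox u_0$ in \eqref{crude}, and so $|v_0|\lessapprox u_0\le d_b(s,t)$.

Otherwise there is $1\le j<N$ with $\|t-j\theta\|<L^{-a}$. Keep $m$ as in Part (2) and put
\[
S=S_{-1}\cdots S_{1-j},\qquad S'=S_{m-1}\cdots S_0,
\]
so that $v_0=Sv_{1-j}$ and $v_m=S'v_0$. By Part (1), $\|S\|\lessapprox1$ and $\|S'\|\lessapprox1$. We claim that
\begin{equation}\label{norm}
1\lessapprox\|S'S\| .
\end{equation}
The product $S'S$ has $n=j+m-1<2N$ factors, and the claim is trivial if $n=0$. Since $g$ is H\"older and $t-j\theta$ is within $L^{-a}$ of $0$, the factor $S_{l-j}$ differs from $DH(g(l\theta))$ by $O(L^{-a\alpha/2}+\delta^{\alpha/2})$ for $1\le l\le n$. By Lemmas \ref{growth} and \ref{lower} there is $C_1$, independent of $a$, such that consecutive products of these derivatives have norm at most $L^{C_1}$, while the full product has norm at least $L^{-C_1}$. If $a$ is large enough and $\delta$ is small, Lemma \ref{products}(a) shows that $S'S$ differs from the full product by at most $L^{-C_1}/2$. This proves \eqref{norm}.

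Choose a unit vector $w_0$ with $|S'Sw_0|=\|S'S\|$ and let $w=Sw_0$. Then $|w|$, $|S'w|$ and their reciprocals are all $\lessapprox1$. Write $v_0=cw+w^\perp$ with $w^\perp$ orthogonal to $w$. Since $\det S=b^{j-1}$,
\[
|w^\perp|=\frac{|\det(v_0,w)|}{|w|}=\frac{|b|^{j-1}|\det(v_{1-j},w_0)|}{|w|}\lessapprox|b|^j|v_{-j}| ,
\]
where we used $|v_{1-j}|\lesssim|v_{-j}|$ and absorbed the constant $1/|b|$. Also $cS'w=v_m-S'w^\perp$, so $|c|\lessapprox|v_m|+|w^\perp|$. Hence
\[
|v_0|\lessapprox|v_m|+|b|^j|v_{-j}| .
\]
Both $t+m\theta$ and $t-j\theta$ lie in $U$. So Lemma \ref{local} gives $|v_m|\lessapprox u_m$ and $|v_{-j}|\lessapprox u_{-j}$, and Lemma \ref{poly}(a) gives $u_m\lessapprox u_0$. We conclude that
\[
|v_0|\lessapprox u_0+|b|^ju_{-j}\le2d_b(s,t).\qedhere
\]
\end{proof}

\end{document}
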